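\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Localization length and wandering exponent]{Localization length and wandering exponent of directed polymers in every dimension}
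\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Brownian directed polymer in $d+1$ dimensions, in a Gaussian environment that is white in time and has a smooth, compactly supported covariance in space. Its localization length is the separation between the endpoints of two paths drawn from the same quenched measure. For every $d$ and every noise strength, we prove the relation $\nu=d+2-\zeta^{-1}$ predicted by Hwa and Fisher. Here $\zeta$ is the wandering exponent, $\nu-d$ is the exponent of the annealed tail of the localization length, uniformly in time, and both are defined as lower limits. For $d=1$ and every symmetric decreasing covariance, we show that the limits exist and that $\nu=\frac32$, a value previously established for the exactly solvable case of white noise. When $\zeta>\frac12$, the quenched tail is stretched exponential and the quenched variance is tight. The proof combines shear invariance with Pr\'ekopa's theorem.

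\bigskip
\noindent\textsc{Keywords:} Directed polymer, stochastic heat equation, localization, log-concavity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Fix $d\ge1$ and a nonzero $\varphi\in C_c^\infty(\R^d)$. Let $\xi$ be a spacetime white noise convolved in space with $\varphi$, so that
\[
\EE\,\xi(t,x)\xi(s,y)=\delta(t-s)R(x-y),\qquad R(x)=\int_{\R^d}\varphi(x+z)\varphi(z)dz.
\]
The amplitude of $\varphi$ plays the role of the inverse temperature and is arbitrary. After a diffusive rescaling, we may assume that $R$ vanishes outside the unit ball. Let $u$ be the It\^o solution of
\begin{equation}\label{e.she}
\partial_tu=\tfrac12\Delta u+u\xi,\qquad u(0,x)=\delta(x).
\end{equation}
If $\E$ denotes the average over a standard Brownian motion $B$, then
\[
u(t,x)=\E[e^{H_t(B)}\delta(B_t-x)],\qquad H_t(B)=\int_0^t\xi(s,B_s)ds-\tfrac12R(0)t.
\]
The quenched polymer measure $\hat\Pb_t$ is the Wiener measure reweighted by $e^{H_t(B)}$ and normalized. Under it, $B_t$ has the density
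\[
\rho(t,x)=\frac{u(t,x)}{\int_{\R^d}u(t,x')dx'}.
\]
We write $\hat\E_t$ for the quenched expectation of one or several independent paths, and reserve $\EE$ and $\PP$ for the noise. The \emph{localization length} is
\[
\ell(t)=B^1_t-B^2_t,
\]
where $B^1,B^2$ are two such paths. Its annealed density and tail are
\[
\bar g(t,x)=\EE\int_{\R^d}\rho(t,y)\rho(t,y+x)dy,\qquad m(t,r)=\int_{|x|>r}\bar g(t,x)dx.
\]
We compare $\ell(t)$ with the displacement of one path, $w(t)=(\EE\hat\E_t|B_t|^2)^{1/2}$, through the exponents
\begin{equation}\label{e.exponents}
\zeta=\liminf_{t\to\infty}\frac{\log w(t)}{\log t},\qquad
\nu=d+\liminf_{r\to\infty}\frac{-\log\sup_{t>0}m(t,r)}{\log r}.
\end{equation}
The second is normalized so that a density decaying like $|x|^{-\nu}$ has exponent $\nu$. It is elementary that $\zeta\in[\frac12,\frac34]$, see \eqref{e.wsigma}. Our main result says that each exponent determines the other.

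\begin{theorem}\label{t.main}
For every $d\ge1$ and every $\varphi$,
\begin{equation}\label{e.HF}
\nu=d+2-\zeta^{-1}.
\end{equation}
If $\zeta>\frac12$, then one of the lower limits in \eqref{e.exponents} is a limit if and only if the other is. In that case, for every $\eps>0$ and all sufficiently large $r$,
\begin{equation}\label{e.tail}
r^{d-\nu-\eps}\le\int_{|x|>r}\bar g(t,x)dx\le r^{d-\nu+\eps}\qquad\text{for all }t\ge r^{1/\zeta+\eps}.
\end{equation}
\end{theorem}

In one spatial dimension we can identify the exponent.

\begin{theorem}\label{t.1d}
Let $d=1$, and let $R$ be nonincreasing on $[0,\infty)$. Then both limits in \eqref{e.exponents} exist, and $\nu=\frac32$. Thus, for every $\eps>0$ and all sufficiently large $r$,
\[
r^{-\frac12-\eps}\le\int_{|x|>r}\bar g(t,x)dx\le r^{-\frac12+\eps}\qquad\text{for all }t\ge r^{\frac32+\eps}.
\]
\end{theorem}

A typical environment behaves very differently from the average. Let $\mathsf V_q(t)=\frac12\hat\E_t|\ell(t)|^2$ be the quenched variance of the endpoint. Define
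\[
\D(t,r)=-\log\inf_{x\in\R^d}\int_{|y-x|>r}\rho(t,y)dy,
\]
so that $e^{-\D(t,r)}$ is the mass outside the best ball of radius $r$.

\begin{theorem}\label{t.quenched}
Suppose $\zeta>\frac12$ and let $\alpha=2-\zeta^{-1}$. For every $\eps\in(0,\alpha)$ and all sufficiently large $r$,
\[
\sup_{t>0}\PP[\D(t,r)\le r^{\alpha-\eps}]\le r^{-\eps/2},\qquad
\sup_{t>0}\PP[\mathsf V_q(t)>r^2]\le r^{-\alpha+\eps}.
\]
If the limits in \eqref{e.exponents} exist, then also $\PP[\D(t,r)>r^{\alpha+\eps}]\le e^{-r^{\eps/2}}$ for all $t\ge r^{1/\zeta+\eps}$.
\end{theorem}

\subsection{Context}

At low temperature a directed polymer is expected to travel much farther than a Brownian motion while remaining, in a fixed environment, close to one favorite path; see \cite{comets} for background. Qualitative forms of endpoint localization are known for general models \cite{BS,BC,BM}. Precise descriptions have come from exact solvability, for the stationary log-gamma polymer \cite{CN} and for the $1+1$ polymer in white noise \cite{DZ}.

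Hwa and Fisher \cite{HF}, building on the droplet picture of \cite{FH}, predicted a quantitative link between wandering and localization. Their starting point is that the shear invariance of the noise forces
\begin{equation}\label{e.2dt}
\EE\hat\E_t|\ell(t)|^2=2dt,
\end{equation}
exactly as if there were no noise. If $\ell(t)$ is typically of order one, then \eqref{e.2dt} must come from rare environments with two competing paths far apart. If the tail is a power law cut off at $t^\zeta$, then \eqref{e.2dt} leaves \eqref{e.HF} as the only possibility. The difficulty is that \eqref{e.2dt} constrains only the largest scale. By itself it says nothing about a fixed $r$ as $t\to\infty$, and does not even give the tightness of $\ell(t)$.

Dunlap, Gu and Li \cite{DGL} confirmed the prediction for the $1+1$ polymer in white noise. Using \cite{DZ} and exponential functionals of the Brownian bridge, they showed that $\ell(t)$ has a limit law whose density is asymptotic to a multiple of $|x|^{-3/2}$. They conjectured that the power $\frac32$ is universal, and pointed to \eqref{e.HF} as a possible way of approaching the wandering exponent in higher dimensions. Theorem~\ref{t.1d} proves the universality of this exponent within a family of models with no known exact solution, at every temperature. Theorem~\ref{t.main} establishes the relation in all dimensions. In particular, $\zeta>\frac12$ holds if and only if the tail of $\ell(t)$ obeys a polynomial bound uniformly in $t$.

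The behavior of $\mathsf V_q(t)$ was left open in \cite{DGL}, in view of simulations of a discrete model \cite{KL} which suggest polynomial growth. Theorem~\ref{t.quenched} rules this out in our setting: $\mathsf V_q(t)$ is tight whenever $\zeta>\frac12$, although its mean is $dt$.

Our results concern exponents and the integrated tail. We do not obtain pointwise asymptotics of $\bar g$, the convergence in law of $\ell(t)$, or the existence of the limits in \eqref{e.exponents} for $d\ge2$.

The main idea is to view $m(t,r)$ as a hazard rate. We introduce a function $q_{t,r}(b)$, which is roughly the probability that the favorite region beats everything beyond distance $r$ by a free energy $b$. Its derivative at zero is $-m(t,r)$. Seen from a sampled path, the environment and the path have a jointly log-concave law, and this makes $q_{t,r}$ log-concave. Hence $m(t,r)\le-b^{-1}\log q_{t,r}(b)$. To show that near ties are rare, it therefore suffices to produce one large gap, even with very small probability. We do this by induction on the length of the polymer. The matching lower bound comes from a conditional version of \eqref{e.2dt}.

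Convexity in the Gaussian variables, through Ehrhard's inequality, has been exploited in \cite{PV}, and for polymers in \cite{LX}; we use it in that form in Lemma~\ref{l.general}(c). The relation between $\zeta$ and the free energy fluctuations, which appears along the way, was proved for lattice models in \cite{chatterjee,AD} under the assumption that the exponents exist. Theorem~\ref{t.1d} requires the value of $\zeta$ for $d=1$. The classical bounds for Gaussian polymers \cite{BTV,mejane} are not sharp enough, so we derive what we need in Section~\ref{s.1d}. That section uses the integration by parts formula and the exchange of paths at a meeting time from Gu--Quastel \cite{GQ}, who applied them to prove the invariance of white noise for the stochastic Burgers equation.

The constants $C,c>0$ depend only on $d$ and $\varphi$ and may change between lines. A unit cube is a cube of the lattice $\Z^d$.

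\section{Log-concavity and concentration}

\subsection{Shear invariance}

For a finite measure $U$ on $\R^d$ and a path functional or event $f$, set
\[
Z_t^U[f]=\int U(dx)\,\E_x[e^{H_t(B)}f(B)],\qquad Z_t^U=Z_t^U[1],
\]
where $B$ starts from $x$ under $\E_x$. Let $\hat\Pb^U_t$ be the associated polymer measure. We write $Z_t^x$ if $U=\delta_x$, and
\[
Z_t=Z_t^0,\qquad F_t=\log Z_t,\qquad a(t)=\EE F_t,\qquad\sigma(t)=1+\sqrt{\Var F_t}.
\]
Given the noise up to time $t-\tau$, the density $\rho(t,\cdot)$ is the endpoint density of $\hat\Pb^U_\tau$ with $U=\rho(t-\tau,\cdot)$, in an independent noise.

We recall three standard facts, for a probability measure $U$. First, $\EE Z_t^U=1$, and Jensen's inequality gives $-\frac12R(0)t\le\EE\log Z_t^U\le0$. Second, Gaussian concentration shows that, given the noise outside a time interval of length $l$, the variable $\log Z_t^U$ differs from its conditional mean by more than $y$ with probability at most $2e^{-y^2/(2R(0)l)}$. Thus $Z_t^U$ has moments of all positive and negative orders, and the continuous function $\sigma$ satisfies $\sigma(t)\le1+\sqrt{R(0)t}$. Third,
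\begin{equation}\label{e.grad}
\EE|\nabla_x\log Z_t^x|^2=R(0)+2a'(t)\le R(0).
\end{equation}
Indeed, by time reversal $x\mapsto\log Z_t^x$ has the law of the KPZ solution with flat initial data, and the equality is the expectation of that equation. The inequality holds because $Z_t$ is a martingale.

For a piecewise linear $\phi$ with $\phi(0)=0$, the noise $\xi^\phi(s,x)=\xi(s,x+\phi(s))$ has the same law as $\xi$. The Cameron--Martin formula gives
\begin{equation}\label{e.shear}
Z_t^U\big[e^{\int_0^t\dot\phi\cdot dB}\big]=e^{\frac12\int_0^t|\dot\phi|^2}Z_t^U(\xi^\phi).
\end{equation}
We record four consequences. For a unit vector $e$, $s\le t$ and $L>0$, the choice $\phi(s')=(s'\wedge s)Le/t$ gives
\begin{equation}\label{e.chernoff}
Z_t^U[e\cdot(B_s-B_0)>L]\le e^{-L^2/2t}Z_t^U(\xi^\phi).
\end{equation}
Now take $\phi(s)=\theta s$. By Jensen's inequality,
\begin{equation}\label{e.jensen}
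\hat\E_t|\theta\cdot B_t|\le\log2+\tfrac12|\theta|^2t+|F_t(\xi^{\phi})-F_t|+|F_t(\xi^{-\phi})-F_t|.
\end{equation}
Since $(3+\log x)^4$ is concave on $[1,\infty)$, the same argument with $|\theta|=1$ yields
\begin{equation}\label{e.fourth}
\EE\hat\E^U_t|B_t-B_0|^4\le Ct^4,\qquad t\ge1.
\end{equation}
Finally, let $U$ have compact support and apply \eqref{e.shear} to $e^{\theta\cdot x}U(dx)$. We get $\EE\log Z_t^U[e^{\theta\cdot B_t}]=\EE\log Z_t^U[e^{\theta\cdot B_0}]+\frac12|\theta|^2t$. Taking the Laplacian at $\theta=0$,
\begin{equation}\label{e.variance}
\EE\hat\E^U_t|B^1_t-B^2_t|^2=\EE\hat\E^U_t|B^1_0-B^2_0|^2+2dt\ge2dt,
\end{equation}
which contains \eqref{e.2dt}.

\subsection{Log-concavity}

We will use the following classical results. Pr\'ekopa's theorem \cite{prekopa} states that the marginals of a log-concave function on Euclidean space are log-concave. By \cite{borell}, weak limits of log-concave laws are log-concave, and a random vector $X$ with such a law exceeds $K$ times the mean of $|X|$ in norm with probability at most $Ce^{-cK}$. Ehrhard's inequality \cite{ehrhard} implies that $y\mapsto\Phi^{-1}(\PP[Y\le y])$ is concave if $Y$ is a convex function of finitely many independent standard Gaussians, where $\Phi$ is the standard normal distribution function.

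The central object of the paper is
\begin{equation}\label{e.defq}
q_{t,r}(b)=\EE\int_{\R^d}\frac{\rho(t,x)\,dx}{1+(e^b-1)\int_{|y-x|>r}\rho(t,y)dy},\qquad b\in\R.
\end{equation}

\begin{proposition}\label{p.lc}
For all $t,r>0$, the annealed law of $B_t$ is log-concave, and so are the functions
\[
b\mapsto q_{t,r}(b),\qquad y\mapsto\EE\frac{Z_t}{Z_t+e^y},\qquad y\mapsto\EE\frac{e^y}{Z_t+e^y}.
\]
\end{proposition}

\begin{proof}
Let $\xi_k(x)=\int_{(k-1)t/n}^{kt/n}\xi(s,x)ds$ for $1\le k\le n$. These are independent stationary Gaussian fields. For $\gamma\in(\R^d)^n$, set
\[
H^n(\gamma)=\sum_{k=1}^n\xi_k(\gamma_k)-\tfrac12R(0)t.
\]
For every continuous path $B$, the variance of $H^n((B_{kt/n})_k)-H_t(B)$ tends to zero, and both terms have variance $R(0)t$. So $\EE\E|e^{H^n}-e^{H_t}|\to0$. The partition functions and, in total variation, the polymer measures therefore converge in probability. Hence it suffices to prove the proposition with $H^n$ in place of $H_t$.

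The vector $(B_{kt/n})_k$ has a density $p(\gamma)$ proportional to $e^{-\mathcal A(\gamma)}$, where $\mathcal A$ is a positive definite quadratic form. For $y\in[-\infty,\infty)$, define
\[
Q(\gamma,b,y)=\EE\,\frac{e^{H^n(\gamma)}p(\gamma)}{\int e^{H^n(\gamma')+b\ONE\{|\gamma_n'-\gamma_n|>r\}}p(\gamma')d\gamma'+e^y}.
\]
Divide by the numerator and substitute $\gamma'=\gamma+\eta$. Since $(\xi_k(\gamma_k+\cdot))_k$ has the same law as $(\xi_k)_k$, we obtain $Q=\EE[X^{-1}]$, where
\[
X=\int e^{H^n(\eta)-H^n(0)-\mathcal A(\eta)-\nabla\mathcal A(\gamma)\cdot\eta+b\ONE\{|\eta_n|>r\}}d\eta+e^{y-H^n(0)-\log p(\gamma)}.
\]
Each exponent is jointly convex in the noise and in $(\gamma,b,y)$. By H\"older's inequality, $X^{-1}$ is jointly log-concave.

Expand the $\xi_k$ in independent standard Gaussians and keep finitely many terms. Pr\'ekopa's theorem then shows that $\EE[X^{-1}]$ is log-concave in $(\gamma,b,y)$. As the truncation is removed, $X$ converges in $L^1$, and $X^{-1}$ stays bounded in $L^2$ by Jensen's inequality. So $Q$ is log-concave, as is $Q(\cdot,\cdot,-\infty)$.

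Now $Q(\cdot,0,-\infty)$ is the annealed density of the path, $\int Q(\gamma,b,-\infty)d\gamma$ is $q_{t,r}(b)$, and $\int Q(\gamma,0,y)d\gamma$ is the second function. Another application of Pr\'ekopa's theorem proves the first three claims. For the last one, $(1+Z_te^{-y})^{-1}$ is already log-concave in the noise and $y$.
\end{proof}

\begin{lemma}\label{l.tails}
For all $t>0$ and $K\ge1$,
\begin{equation}\label{e.tails}
\PP[|F_t-a(t)|>K\sigma(t)]+\EE\hat\Pb_t[|B_t|>Kw(t)]\le Ce^{-cK}.
\end{equation}
Moreover,
\begin{equation}\label{e.wsigma}
dt\le w(t)^2\le C(\EE\hat\E_t|B_t|)^2\le Ct\sigma(t).
\end{equation}
\end{lemma}

\begin{proof}
Write $a=a(t)$, $\sigma=\sigma(t)$ and $f(y)=\EE[Z_t/(Z_t+e^y)]$. Chebyshev's inequality gives $f(a-10\sigma)\ge\frac12$ and $f(a+10\sigma)\le\frac14$. By log-concavity, $f(a+K\sigma)\le Ce^{-cK}$. Since $\PP[F_t>y]\le2f(y)$, this controls the upper tail of $F_t$. The lower tail follows in the same way from $1-f$.

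The bound on $B_t$ and the middle inequality in \eqref{e.wsigma} follow from the log-concavity of its annealed law. The first inequality follows from \eqref{e.2dt}, and the last from \eqref{e.jensen} with $|\theta|^2=\sigma/t$.
\end{proof}

\subsection{General initial measures}

We will restart the polymer from its endpoint distribution, so we need estimates that are uniform in $U$. Let $\mathcal C_L$ be the set of paths with $\sup_{s\le\tau}|B_s-B_0|\le L$.

\begin{lemma}\label{l.general}
Let $\tau,K\ge1$, $a=a(\tau)$ and $\sigma=\sigma(\tau)$. Let $U$ be a probability measure supported in $N$ unit cubes. There is a constant $C_0$ such that:
\begin{enumerate}
\item[(a)] $\PP[|\log Z_\tau^U-a|>K\sigma]\le CNe^{-cK}$.
\item[(b)] If $L^2\ge C_0K\tau\sigma$, then $\PP[Z_\tau^U[\mathcal C_L^c]>e^{a-K\sigma}]\le CN\tau e^{-cK}$.
\item[(c)] If $N=1$ and $\sigma\ge C_0$, then $\PP[\log Z_\tau^U\ge a+K\sigma]\ge e^{-CK^2}$.
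\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Y=\int\log Z_\tau^x\,U(dx)$. By Jensen's inequality and \eqref{e.tails},
\begin{equation}\label{e.Y}
\log Z_\tau^U\ge Y,\qquad\EE Y=a,\qquad\EE e^{c|Y-a|/\sigma}\le C.
\end{equation}
This proves the bound on the lower tail.

For the upper tail, let a bar denote conditional expectation given the noise after time $1$. For $x$ in a unit cube, the time-one heat kernel centered at $x$ is at most $C$ times the sum of the kernels centered at the corners. Hence $\bar Z^U_\tau\le C\max_k\bar Z_\tau^k$, where $k$ ranges over at most $2^dN$ corners. By Jensen's inequality, $\log Z_\tau^k-\log\bar Z_\tau^k$ is bounded below by a conditionally Gaussian variable with mean $-R(0)/2$. Therefore
\[
\PP[\log\bar Z_\tau^k>y+R(0)]\le2\PP[F_\tau>y].
\]
Markov's inequality gives $\PP[Z^U_\tau>e^{K/2}\bar Z^U_\tau]\le e^{-K/2}$. We conclude by \eqref{e.tails} and a union bound.

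(b) We may assume $K\ge\log\tau$, as otherwise the bound is trivial. A path outside $\mathcal C_L$ does one of two things: some coordinate of $B_j-B_0$ exceeds $L/(2\sqrt d)$ in absolute value at an integer time $j\le\tau$, or the path oscillates by more than $L/2$ between consecutive integer times.

By \eqref{e.chernoff} and (a), outside an event of probability $CN\tau e^{-cK}$, paths of the first kind contribute at most
\[
2d\tau e^{-L^2/(8d\tau)}e^{a+K\sigma}\le\tfrac12e^{a-K\sigma}.
\]
The contribution of the second kind has expectation at most $C\tau e^{-cL^2}$. Since $a\ge-R(0)\tau/2$, Markov's inequality finishes the proof when $C_0$ is large.

(c) By \eqref{e.grad}, $Y$ is within $\sqrt{dR(0)}$ of $\log Z_\tau^x$ in $L^2$ for any $x$ in the cube. So $\|Y-a\|_2\ge\sigma/2$, whereas $\|Y-a\|_4\le C\sigma$ by \eqref{e.Y}. H\"older's inequality gives $\EE(Y-a)_+=\EE(Y-a)_-\ge c\sigma$, and then
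\[
\PP[Y\le a]\ge c,\qquad\PP[Y>a+c\sigma]\ge c.
\]
The variable $Y$ is a limit in probability of convex functions of finitely many Gaussians, obtained by truncating the expansion of $H_\tau$ in an orthonormal basis. Thus Ehrhard's inequality applies to $Y$. The concave function $\Phi^{-1}(\PP[Y\le\cdot])$ is at least $-C$ at $a$ and at most $C$ at $a+c\sigma$. It is therefore at most $CK$ at $a+K\sigma$. Since $\log Z_\tau^U\ge Y$, the claim follows.
\end{proof}

\section{Derivation of the tail exponent}

We have $q_{t,r}(0)=1$ and $q_{t,r}'(0)=-m(t,r)$. Proposition~\ref{p.lc} therefore gives
\begin{equation}\label{e.hazard}
m(t,r)\le\frac{-\log q_{t,r}(b)}{b}\le\frac{-\log q_{t,r}(b')}{b'},\qquad0<b\le b'.
\end{equation}
The function $q$ is related to $\D$ by
\begin{equation}\label{e.qD}
\tfrac14\PP[\D(t,r/2)>b]\le q_{t,r}(b)\le1-\tfrac12\PP[\D(t,r)\le b-1],\qquad b\ge1.
\end{equation}
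Indeed, if $\D(t,r/2)>b$, then the denominator in \eqref{e.defq} is at most $2$ on a ball of mass at least $\frac12$. If $\D(t,r)\le b-1$, then it is at least $2$ everywhere.

For large $r$, define the time and energy scales
\begin{equation}\label{e.TS}
T(r)=\inf\Big\{t>0:t\sigma(t)=\frac{r^2}{\log^6r}\Big\},\qquad S(r)=\sigma(T(r))=\frac{r^2}{T(r)\log^6r}.
\end{equation}
The function $T$ is increasing for large $r$, and $r\le T(r)\le r^2$ because $1\le\sigma(t)\le1+\sqrt{R(0)t}$.

\subsection{Upper bound}

\begin{proposition}\label{p.upper}
Suppose that $\sigma(t)\ge t^{2z-1-o(1)}$ for some $z>\frac12$. Then $S(r)\ge r^{2-1/z-o(1)}$. Moreover, there is $r_0$ such that for all $r\ge r_0$, $t>0$ and $b\ge0$,
\begin{equation}\label{e.upper}
m(t,r)\le\frac{\log^5r}{S(r)},\qquad\PP[\D(t,r)\le b]\le\frac{2(b+1)\log^5r}{S(r)}.
\end{equation}
\end{proposition}

The hypothesis gives $T(r)\le r^{1/z+o(1)}$, so the bound on $S$ is immediate. For \eqref{e.upper}, we first show that localization on a very coarse scale can be improved at a moderate cost in probability.

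\begin{lemma}\label{l.force}
Assume the hypothesis of Proposition~\ref{p.upper} and fix $A\ge1$. The following holds for all large $r$. Let $U$ be a probability measure with mass at most $e^{-r^5}$ outside some ball of radius $r^A$. With probability at least $e^{-C\log^4r}$, the endpoint distribution of $\hat\Pb^U_{T(r)}$ has mass less than $e^{-S(r)}$ outside some ball of radius $r/2$.
\end{lemma}

\begin{proof}
Set $\tau=T(r)$, $a=a(\tau)$, $\sigma=S(r)$, $L=r/8$ and $K=\log^2r$. Write $U=U_{\rm in}+U_{\rm out}$, where $U_{\rm in}$ is the restriction to the given ball. That ball is covered by $N\le Cr^{Ad}$ unit cubes. One of them has $U_{\rm in}$-mass at least $1/(2N)\ge e^{-K}$. Let $U_0$ be the restriction of $U_{\rm in}$ to this cube, and let $x_0$ be a point of the cube. Let $U_1$ be the restriction of $U_{\rm in}$ to $\{|x-x_0|>3L\}$. Consider the events
\begin{align*}
E_0&=\{Z_\tau^{U_0}[\mathcal C_L]\ge e^{a+2K\sigma}\},\\
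E_1&=\{Z_\tau^{U_1}[\mathcal C_L]\le e^{a+K\sigma}\},\\
E_2&=\{Z_\tau^{U_{\rm in}}[\mathcal C_L^c]+Z_\tau^{U_{\rm out}}\le2e^a\}.
\end{align*}

Since $\tau\sigma=r^2/\log^6r$, Lemma~\ref{l.general}(b) applies with $\log^5r$ in place of $K$. Also $\EE Z_\tau^{U_{\rm out}}\le e^{-r^5}$ and $a\ge-Cr^2$. Hence $\PP[E_2^c]\le e^{-c\log^5r}$ for large $r$.

Since $\sigma\to\infty$, Lemma~\ref{l.general}(c) applies with $4K$ in place of $K$. It shows that $Z_\tau^{U_0}\ge e^{a+3K\sigma}$ with probability at least $e^{-C\log^4r}$. On $E_2$ this inequality implies $E_0$, so $\PP[E_0]\ge e^{-C\log^4r}$. Lemma~\ref{l.general}(a) gives $\PP[E_1]\ge\frac12$.

The paths defining $E_0$ stay within distance $L+\sqrt d$ of $x_0$, and those defining $E_1$ stay beyond distance $2L$. As $R$ has range one, these two events are independent. Thus
\[
\PP[E_0\cap E_1\cap E_2]\ge\tfrac12\PP[E_0]-\PP[E_2^c]\ge e^{-C\log^4r}.
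\]
A path ending farther than $4L=r/2$ from $x_0$ is counted in the partition functions of $E_1$ or $E_2$. On the intersection of the three events, the polymer probability of such paths is at most $3e^{-K\sigma}<e^{-\sigma}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.upper}]
Fix $A\ge1$ with $A(2-1/z)>6$, so that $S(r^A)\ge r^6$ for large $r$. We claim that, for some $r_0$,
\begin{equation}\label{e.claim}
-\log q_{t,r}(S(r))\le\log^5r\qquad\text{for all }r\ge r_0,\ t>0.
\end{equation}
By \eqref{e.hazard} and \eqref{e.qD}, the bound \eqref{e.claim} for a given pair $(t,r)$ implies \eqref{e.upper} for that pair. The second inequality in \eqref{e.upper} is trivial when $b+1>S(r)$. In the rest of the proof, ``large $r$'' means a threshold that does not depend on $t$.

Suppose first that $t\le T(r)$. By \eqref{e.chernoff} and Chebyshev's inequality, with probability at least $\frac12$,
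\[
\hat\Pb_t[|B_t|>r/2]\le2d\exp\Big(-\frac{r^2}{8dt}+C\sigma(t)\Big).
\]
The definition \eqref{e.TS} gives $r^2/t\ge\max(\sigma(t),S(r))\log^6r$. So the right side is less than $e^{-S(r)}$ for large $r$, and \eqref{e.qD} gives $q_{t,r}(S(r))\ge\frac18$.

We now prove \eqref{e.claim} by induction on $\lceil t\rceil$, for all $r\ge r_0$ at once. The previous paragraph covers $t\le1$. Let $t>T(r)$ and put $s=t-T(r)\le t-1$. The induction hypothesis for the pair $(s,r^A)$ gives
\[
\PP[\D(s,r^A)\le r^5]\le\frac{2(r^5+1)A^5\log^5r}{r^6}\le\frac12
\]
for large $r$. On the complementary event, Lemma~\ref{l.force} applies to $U=\rho(s,\cdot)$ and the noise after time $s$. By \eqref{e.qD},
\[
q_{t,r}(S(r))\ge\tfrac14\PP[\D(t,r/2)>S(r)]\ge\tfrac18e^{-C\log^4r}\ge e^{-\log^5r}.
\]
This closes the induction.
\end{proof}

\subsection{Lower bound}

The upper bound confines the endpoint distribution at time $t-\tau$ to one region. The noise in the remaining time creates a variance of at least $d\tau$, by \eqref{e.variance}. The upper bound also prevents short separations from carrying this variance, so long ones must occur.

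\begin{proposition}\label{p.lower}
Suppose that $\sigma(t)=t^{2z-1+o(1)}$ for some $z>\frac12$, and let $\alpha=2-1/z$. For every $\eps>0$ and all large $r$, we have $m(t,r)\ge r^{-\alpha-\eps}$ whenever $t\ge r^{1/z+\eps}$.
\end{proposition}

\begin{proof}
Fix a small $\delta\in(0,\eps)$ and set
\[
\tau=r^{1/z+\delta}<t,\quad L=\tau^{z+\delta},\quad K=\log^2\tau,\quad a=a(\tau),\quad\sigma=\sigma(\tau).
\]
Let $A$ be as in the previous proof, and let $U=\rho(t-\tau,\cdot)$. We have $S(L)\ge\tau^{2z-1+\alpha\delta-o(1)}$ and $\sigma=\tau^{2z-1+o(1)}$. So \eqref{e.upper} shows that, with probability at least $\frac12$,
\[
\D(t-\tau,L)>3K\sigma\qquad\text{and}\qquad\D(t-\tau,L^A)>L^5.
\]
Fix a realization of $U$ with these properties; until further notice, $\EE$ averages only over the noise after time $t-\tau$. We can write $U=U'+U''+U'''$, where
\begin{itemize}
\item $U'$ has mass at least $\frac12$ and is supported in a ball of radius $L$;
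\item $U''$ has mass at most $e^{-3K\sigma}$ and is supported in a ball of radius $L^A$;
\item $U'''$ has mass at most $e^{-L^5}$.
\end{itemize}
Note that $L^2\ge2C_0K\tau\sigma$ for large $r$. Apply Lemma~\ref{l.general}(a) to $U'$ and $U''$, Lemma~\ref{l.general}(b) to $U'$, and Markov's inequality to $U'''$. Outside an event of probability $e^{-cK}$,
\[
Z_\tau^{U'}\ge\tfrac12e^{a-K\sigma},\qquad Z_\tau^{U''}+Z_\tau^{U'''}+Z_\tau^{U'}[\mathcal C_L^c]\le3e^{a-2K\sigma}.
\]
Consequently,
\begin{equation}\label{e.TV}
\EE\|\hat\Pb^U_\tau-\hat\Pb^{U'}_\tau\|_{\rm TV}+\EE\hat\Pb^{U'}_\tau[\mathcal C_L^c]\le Ce^{-c\log^2\tau}.
\end{equation}

Let $\ell=B^1_\tau-B^2_\tau$. For two paths in $\mathcal C_L$ started from $U'$, we have $|\ell|\le4L$. Also $\EE\hat\E^{U'}_\tau|\ell|^4\le C(L^4+\tau^4)$ by \eqref{e.fourth}. Combining \eqref{e.variance}, the Cauchy--Schwarz inequality and \eqref{e.TV}, we obtain for large $r$
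\[
2d\tau\le\EE\hat\E^{U'}_\tau|\ell|^2\le\EE\hat\E^U_\tau(|\ell|\wedge4L)^2+1.
\]
Averaging over $U$ now gives
\[
\frac\tau2\le\EE\hat\E_t(|\ell(t)|\wedge4L)^2\le\int_0^r2s\,m(t,s)ds+16L^2m(t,r).
\]
By \eqref{e.upper}, the integral is at most $r^{1/z+o(1)}\le\tau/4$, uniformly in $t$. Therefore
\[
m(t,r)\ge\frac{\tau}{64L^2}=\frac1{64}\,r^{-(1/z+\delta)(2z-1+2\delta)}.
\]
Choosing $\delta$ small enough completes the proof.
\end{proof}

\subsection{Proof of Theorems~\ref{t.main} and~\ref{t.quenched}}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $m(r)=\sup_tm(t,r)$ and $r_t=w(t)\log^2t$. By \eqref{e.tails}, $m(t,r)\le Ce^{-cr/w(t)}$. Hence \eqref{e.2dt} gives, for large $t$,
\begin{equation}\label{e.sumrule}
2dt=\int_0^\infty2r\,m(t,r)dr\le1+\int_0^{r_t}2r\,m(r)dr.
\end{equation}
If $m(r)\le Cr^{-\beta}$ with $0\le\beta<2$, then $t\le Cr_t^{2-\beta}$, so $\beta\le2-1/\zeta$. This proves $\nu-d\le2-1/\zeta$.

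The reverse inequality is trivial if $\zeta=\frac12$. If $\zeta>\frac12$, then \eqref{e.wsigma} gives $\sigma(t)\ge t^{2\zeta-1-o(1)}$. Proposition~\ref{p.upper} with $z=\zeta$ yields, for large $r$,
\begin{equation}\label{e.mT}
m(r)\le T(r)r^{-2}\log^{11}r,\qquad T(r)\le r^{1/\zeta+o(1)}.
\end{equation}
This proves \eqref{e.HF} and the upper bound in \eqref{e.tail}.

Let $\zeta>\frac12$ from now on. We claim that if either lower limit in \eqref{e.exponents} is a limit, then
\begin{equation}\label{e.Tlower}
T(r)\ge r^{1/\zeta-o(1)}.
\end{equation}
If $m(r)=r^{d-\nu+o(1)}$, this follows directly from \eqref{e.mT}. Suppose instead that $w(t)=t^{\zeta+o(1)}$. Inserting \eqref{e.mT} into \eqref{e.sumrule} and using the monotonicity of $T$, we get $t\le CT(r_t)\log^{12}t$. For any small $\delta>0$, the choice $t=r^{1/\zeta-\delta}$ has $r_t\le r$ for large $r$, and \eqref{e.Tlower} follows.

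By definition, $s\sigma(s)\le r^2$ for every $s\le T(r)$. Thus \eqref{e.Tlower} implies $\sigma(s)\le s^{2\zeta-1+o(1)}$. By \eqref{e.wsigma}, $w(s)=s^{\zeta+o(1)}$. Proposition~\ref{p.lower} gives the lower bound in \eqref{e.tail}, and hence $m(r)=r^{d-\nu+o(1)}$. So both limits exist.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.quenched}]
The first bound follows from \eqref{e.upper} and $S(r)\ge r^{\alpha-o(1)}$.

For the second, let $r_j=2^jr/4$. By \eqref{e.upper} and a union bound, outside an event of probability $r^{-\alpha+o(1)}$ we have $\D(t,r_j)>3\log r_j$ for all $j\ge0$. Then there are balls of radius $r_j$ whose complements have mass at most $r_j^{-3}$. Each has mass greater than $\frac12$, so it meets the first one, whose center we call $x_0$. The mass at distance more than $3r_j$ from $x_0$ is therefore at most $r_j^{-3}$. Hence, for large $r$,
\[
\mathsf V_q(t)\le\int|x-x_0|^2\rho(t,x)dx\le9r_0^2+\sum_{j\ge0}36r_j^{-1}\le r^2.
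\]

Finally, \eqref{e.qD} and \eqref{e.hazard} give $\PP[\D(t,r)>b]\le4e^{-b\,m(t,2r)}$. Take $b=r^{\alpha+\eps}$ and apply \eqref{e.tail} with $\eps/3$ in place of $\eps$.
\end{proof}

\section{The $1+1$ dimensional case}\label{s.1d}

In this section $d=1$ and $R$ is nonincreasing on $[0,\infty)$. Theorem~\ref{t.1d} will follow from the previous section and two estimates.

\begin{proposition}\label{p.1d}
For large $t$, we have $\sigma(t)\ge t^{1/3}\log^{-3}t$ and $w(t)\le t^{2/3}e^{C\sqrt{\log t}}$.
\end{proposition}

Both estimates express the fact that two polymers with the same starting point and different drifts stay in contact only briefly after their last meeting.

\subsection{Integration by parts}

Fix a large $t$. Let $F^\theta(y)$ be the logarithm of the partition function for a Brownian motion that starts from $y$ and has drift $\theta$. As a process in $y$, it has the law of $\log Z_t^y$. Write $F^\theta=F^\theta(0)$, and let $\hat\Pb^\theta$ be the corresponding polymer measure.

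For $\theta\in[0,1]$, sample $B$ from $\hat\Pb^\theta$ and $B'$ from $\hat\Pb^0$, independently given the noise. Let $\mathsf P$ be their annealed joint law, with expectation $\mathsf E$. Define
\[
\eta=B-B',\qquad\lambda=\sup\{s\le t:\eta_s=0\},\qquad I=\int_\lambda^t|R'(\eta_s)|ds.
\]
With respect to two independent standard Brownian motions, $\mathsf P$ has the density
\begin{equation}\label{e.density}
e^{\theta B_t-\theta^2t/2}\Psi(B,B'),\qquad\Psi(B,B')=\EE\,e^{H_t(B)+H_t(B')-F^\theta-F^0}.
\end{equation}

\begin{lemma}\label{l.ibp}
Let $j_\theta(s)=\mathsf E[|R'(\eta_s)|\tanh(\theta|\eta_t|/2)\ONE_{s>\lambda}]$. Then
\[
\Cov(\partial_yF^\theta(0),F^0)=-\int_0^tj_\theta(s)ds,\qquad\Cov(\partial_\theta F^\theta,F^0)=-\int_0^ts\,j_\theta(s)ds.
\]
\end{lemma}

\begin{proof}
The function $F^\theta(y)$ is the logarithm of the average of $e^{H_t}$ over the paths $y+\theta s+B_s$. Since $\xi$ is smooth in space and the partition function has all negative moments, we may differentiate in every $L^p$. The two derivatives are
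\[
\hat\E^\theta\int_0^tk(s)\partial_x\xi(s,B_s)ds,
\]
with $k(s)=1$ and $k(s)=s$ respectively. Both have mean zero, since the law of $F^\theta(y)$ does not depend on $(y,\theta)$.

For fixed paths $B$ and $\tilde B$, the inner integral is Gaussian, and its covariance with $H_t(\tilde B)$ is $\int_0^tk(s)R'(B_s-\tilde B_s)ds$. Integrate it by parts against $F^0e^{H_t(B)-F^\theta}$. The derivative of $e^{H_t(B)}$ contributes nothing, because $R'(0)=0$. The derivative of $e^{-F^\theta}$ produces the average of $R'(B_s-\tilde B_s)$ over two samples from $\hat\Pb^\theta$, which vanishes because $R'$ is odd. The derivative of $F^0$ leaves
\[
\int_0^tk(s)\,\mathsf ER'(\eta_s)ds.
\]

It remains to compute $\mathsf ER'(\eta_s)$. The function $\Psi$ depends only on the unordered pairs $\{B_s,B_s'\}$, that is, on $B+B'$ and $|\eta|$. Under the Wiener measure, given these two processes, the excursions of $\eta$ have independent fair signs. The factor $e^{\theta B_t}=e^{\theta(B_t+B_t')/2}e^{\theta\eta_t/2}$ in \eqref{e.density} biases only the sign on $(\lambda,t]$, and gives it the mean $\tanh(\theta|\eta_t|/2)$. Since $R'(x)=-\operatorname{sgn}(x)|R'(x)|$, we obtain $\mathsf ER'(\eta_s)=-j_\theta(s)$.
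\end{proof}

\subsection{Contact after the last meeting}

\begin{lemma}\label{l.contact}
Uniformly in $\theta\in[0,1]$, as $t\to\infty$,
\[
\mathsf EI\le e^{C\sqrt{\log t}},\qquad\mathsf P\big[|\eta_t|\ge1,\ I<c\log^{-2}t\big]\to0.
\]
\end{lemma}

\begin{proof}
Divide $[0,t]$ into $2^n$ blocks $[t_k,t_{k+1}]$ of common length $h\in[1,2)$.

\emph{Step 1: increments over a block.} We claim that, for $v=C\sqrt{\log t}$ with $C$ large,
\begin{equation}\label{e.speed}
\mathsf P\big[\max_k|\eta_{t_{k+1}}-\eta_{t_k}|>v\big]\le t^{-3}.
\end{equation}
The annealed law of $B_s-\theta s$ is that of $B'$, so it suffices to consider one polymer without drift.

Let $[s,s+2l]$ be a dyadic subinterval of $[0,t]$ with $l\ge h$. Put $X=2B_{s+l}-B_s-B_{s+2l}=\int\dot\phi\,dB$, where $\phi$ is the tent of height $l$ over this interval. By \eqref{e.shear},
\[
\hat\E_te^{\kappa X}=\exp\big(\kappa^2l+F_t(\xi^{\kappa\phi})-F_t\big).
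\]
Given the noise outside the interval, the two free energies have the same law. By Gaussian concentration, they differ by at most $C\sqrt{l\log t}$ outside an event of probability $t^{-5}$. Taking $\kappa=\pm y/(2l)$, we get
\[
\EE\hat\Pb_t[|X|>y]\le2t^{-5}+2\exp\big(-y^2/(4l)+C\sqrt{l\log t}\big).
\]
This is at most $4t^{-5}$ for $y=C'l^{3/4}\sqrt{\log t}$ with $C'$ large.

The mean velocity over either half of the interval differs from that over the whole interval by $|X|/(2l)$, and $l^{-1/4}$ is summable over dyadic $l\ge1$. The mean velocity over $[0,t]$ is at most $1$ outside an event of probability $Ce^{-ct^{1/4}}$, by Lemma~\ref{l.tails}. A union bound over the at most $t$ dyadic intervals proves \eqref{e.speed}.

\emph{Step 2: comparison with a bridge.} By the Cameron--Martin formula for the noise,
\[
\Psi(B,B')=e^{\int_0^tR(\eta_s)ds}\,\EE\,e^{-\tilde F^\theta-\tilde F^0},
\]
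where the tilde indicates that $\xi(s,x)$ is replaced by $\xi(s,x)+R(x-B_s)+R(x-B_s')$. Since $R$ is bounded, changing the two paths inside one block changes $\Psi$ by a factor between $e^{-C}$ and $e^C$.

Condition on $B+B'$ and on $\eta$ outside the interior of a block. It follows that the law of $\eta$ in the block has a density between $e^{-C}$ and $e^C$ with respect to a Brownian bridge of variance $2$ per unit time.

\emph{Step 3: the upper bound.} Such a bridge from $x$ to $y$, with $x,y\ge b$, reaches the level $b$ with probability $e^{-(x-b)(y-b)/h}$. Suppose that its endpoints satisfy $|x-y|\le v$.

If $|x|,|y|>v$, the bridge visits $[-1,1]$ with probability at most $e^{-(v-1)^2/2}\le t^{-3}$. Otherwise, the probability of visiting $[-1,1]$ is at most $e^{3v}$ times that of hitting zero. This is clear if $xy\le0$. If $xy>0$ and $|x|,|y|\ge1$, the ratio is $e^{(|x|+|y|-1)/h}$. In the remaining case, the probability of hitting zero is $e^{-xy/h}\ge e^{-v-1}$.

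Let $V_k$ be the event that $\eta$ visits $[-1,1]$ in block $k$. The event $\{\lambda<t_{k+1}\}$ is determined by $\eta$ on $[t_{k+1},t]$. So Step 2 and \eqref{e.speed} give
\[
\mathsf P[V_k,\ \lambda<t_{k+1}]\le Ce^{3v}\,\mathsf P[t_k\le\lambda<t_{k+1}]+Ct^{-3}.
\]
The events on the right are disjoint. Since $R'$ is bounded and supported in $[-1,1]$, summing over $k$ yields $\mathsf EI\le Ce^{3v}$.

\emph{Step 4: the lower bound.} Choose an interval $[x_0-\delta,x_0+\delta]\subset(0,1)$ on which $|R'|\ge c$. We claim that, with probability tending to one,
\[
|\eta_s-\eta_{s'}|\le\delta\qquad\text{whenever }|s-s'|\le\log^{-2}t.
\]
By \eqref{e.speed}, the linear interpolation of $\eta$ along the blocks moves by at most $v\log^{-2}t\to0$ over such an interval. By Step 2, the probability that the remainder moves by more than $\delta/4$ over such an interval within a given block is at most $Ce^{-c\log^2t}$. There are at most $t$ blocks, so the claim follows.

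If $|\eta_t|\ge1$, then $|\eta|$ passes through $x_0$ after time $\lambda$. On the event of the claim, it then spends a time at least $\log^{-2}t$ in $[x_0-\delta,x_0+\delta]$ before time $t$. Hence $I\ge c\log^{-2}t$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.1d}}

\begin{proof}[Proof of Proposition~\ref{p.1d}]
The variables $F^\theta$ and $F^0$ have the same law. By Lemmas~\ref{l.ibp} and~\ref{l.contact}, for $\theta\in[0,1]$,
\[
\EE(F^\theta-F^0)^2=2\int_0^\theta\int_0^ts\,j_{\theta'}(s)ds\,d\theta'\le2t\theta e^{C\sqrt{\log t}}.
\]
By reflection, the same bound holds for $F^{-\theta}-F^0$. Inserting these into \eqref{e.jensen} with $\theta=t^{-1/3}$, and using \eqref{e.wsigma}, proves the bound on $w(t)$.

For the bound on $\sigma=\sigma(t)$, take $\theta=K\sqrt{\sigma/t}$ with $K$ a large constant. Then $\theta\le1$ for large $t$. The variables $B_t-\theta t$ and $B_t'$ both have second moment $w(t)^2\le Ct\sigma$. So $\eta_t\ge\theta t/2$ with probability at least $\frac34$. On that event, $\eta_t\ge1$ and $\theta\eta_t\ge1$. Lemma~\ref{l.contact} gives
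\begin{equation}\label{e.Jlower}
J:=\int_0^tj_\theta(s)ds=\mathsf E[I\tanh(\theta|\eta_t|/2)]\ge c\log^{-2}t.
\end{equation}

To bound $J$ from above, consider
\[
\Pi=\partial_yF^\theta(0)-\partial_yF^0(0)+\theta=\partial_y\log\hat\E^{\delta_y}_te^{\theta B_t}\Big|_{y=0}.
\]
We have $\EE\Pi=\theta$, and $\|\Pi\|_2\le C$ by \eqref{e.grad}. Moreover $\Pi\ge0$, because the endpoint is stochastically increasing in the starting point. To see this, take two polymers from different starting points. Exchanging them after their first meeting preserves their joint law, and if they never meet, their endpoints are ordered.

Since $j_0=0$, Lemma~\ref{l.ibp} gives $J=\EE[\Pi\,(a(t)-F^0)]$. By \eqref{e.tails} and the Cauchy--Schwarz inequality,
\begin{align*}
J&\le\theta\sigma\log^2t+\|\Pi\|_2\,\big\|(a(t)-F^0-\sigma\log^2t)_+\big\|_2\\
&\le K\sigma^{3/2}t^{-1/2}\log^2t+C\sigma e^{-c\log^2t}.
\end{align*}
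Comparing with \eqref{e.Jlower}, we get $\sigma\ge ct^{1/3}\log^{-8/3}t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.1d}]
By Proposition~\ref{p.1d}, Proposition~\ref{p.upper} applies with $z=\frac23$ and gives $\nu\ge\frac32$. Then \eqref{e.HF} gives $\zeta\ge\frac23$. Together with the upper bound on $w(t)$, this shows that $w(t)=t^{2/3+o(1)}$. The remaining claims follow from Theorem~\ref{t.main}.
\end{proof}

\begin{remark}
Suppose that the limits in \eqref{e.exponents} exist and $\zeta>\frac12$, and let $\alpha=2-\zeta^{-1}$. Integrating \eqref{e.tail} and using the cutoff \eqref{e.tails}, we find that $\EE\hat\E_t|\ell(t)|^p$ is bounded in $t$ for $0<p<\alpha$, and equals $t^{\zeta(p-\alpha)+o(1)}$ for $p>\alpha$. In the setting of Theorem~\ref{t.1d}, the threshold is $p=\frac12$ and the growth is $t^{(2p-1)/3+o(1)}$. By Theorem~\ref{t.quenched}, the mass beyond distance $r$ from the favorite region is typically $\exp(-r^{1/2+o(1)})$ in that setting. So the growth of these moments is due entirely to rare environments.
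\end{remark}

\end{document}
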